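\documentclass[11pt,twoside]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\pmo}{\{\pm 1\}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Las}{Las}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\range}{range}

\title[Exact lifting and infinite integrality gaps]{Bad instances for every small positive semidefinite operator: exact lifting and infinite integrality gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study semidefinite relaxations of 0,1 programs whose lifted variables may stand for arbitrary functions on the hypercube. We prove that for every $\alpha>0$ there is a constant $m$ such that every relaxation of this kind with $mn$ original variables and size at most $2^n$ is dominated, on some $n$ of the variables, by level $\alpha n$ of the Lasserre hierarchy. The comparison has no error term and needs no assumption on coefficients or conditioning. As a consequence, every semidefinite relaxation of the perfect matching polytope of $K_N$ of size at most $2^{cN}$ has an infinite integrality gap. In matrix terms, $(|M\cap\delta(U)|-\rho)_{U,M}$ has positive semidefinite rank $2^{\Omega(N)}$, uniformly over all $\rho\in(0,1]$. We also show that every semidefinite relaxation of Max 3-XOR of size at most $2^{cN}$ assigns value $1$ to an instance whose optimum is close to $1/2$.
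\end{abstract}

\maketitle

\section{Introduction}

Let $P\subseteq[0,1]^n$ be the linear relaxation of a 0,1 program, and let $P_I:=\conv(P\cap\set{0,1}^n)$ be its integer hull. A \emph{lift-and-project} operator tightens $P$ by introducing variables that stand for functions on $\set{0,1}^n$, constraining them, and projecting back. The operators of Sherali and Adams~\cite{SA90}, Lov\'asz and Schrijver~\cite{LS91} and Lasserre~\cite{Las01} use polynomials of low degree. Bienstock and Zuckerberg~\cite{BZ04} showed that other functions can be much more effective on some problems.

Au and Tun\c{c}el~\cite{AT18} tested the strongest of the known positive semidefinite operators on the \emph{chipped} and \emph{cropped} hypercubes
\begin{align*}
P_{n,\rho}&:=\Big\{x\in[0,1]^n:\ \sum_{i=1}^n x_i\le n-\rho\Big\},\\
Q_{n,\rho}&:=\Big\{x\in[0,1]^n:\ \sum_{i\in S}(1-x_i)+\sum_{i\notin S}x_i\ge\rho,\ \forall S\subseteq[n]\Big\}.
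\end{align*}
Building on Cheung~\cite{Che07} and on Kurpisz, Lepp\"anen and Mastrolilli~\cite{KLM15}, they gave explicit ranges of $\rho$ in which these sets have Lasserre rank $n$. They closed by suggesting that operators with better chosen variables might succeed where the known ones fail. This leads to the question we address: is there \emph{any} choice of lifted variables that avoids the bad instances of the Lasserre operator?

Lower bounds against arbitrary lifts go back to Yannakakis~\cite{Yan91}. For linear lifts they were proved by Fiorini, Massar, Pokutta, Tiwary and de~Wolf~\cite{FMPTW15} and by Rothvoss~\cite{Rot17}, and for semidefinite lifts by Lee, Raghavendra and Steurer~\cite{LRS15}. The two results closest to ours are recent. OpenAI~\cite{Ope26} proved that for each \emph{fixed} $\rho\in(0,1)$ the matrix
\begin{equation}\label{eq:matching}
\big(|M\cap\delta(U)|-\rho\big)_{U,M},
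\end{equation}
indexed by the odd vertex sets $U$ and the perfect matchings $M$ of $K_N$, has positive semidefinite rank $2^{\Omega(N)}$. Kothari and Lin~\cite{KL26} proved that, for each fixed $\eps>0$, size $\exp(\Omega(N/\log^2N))$ is needed to distinguish $(1-\eps)$-satisfiable from $(\frac12+\eps)$-satisfiable instances of 3-XOR.

Both statements need a margin, and the general lifting theorems in~\cite{LRS15,KL26} become vacuous as the margin tends to zero. Small margins cannot be ignored, however. The instances of Lasserre rank $n$ in~\cite{AT18} have exponentially small $\rho$, and a relaxation that is infeasible by any margin at all certifies that $P_I=\emptyset$. Moreover, exponentially small margins allow a linear program to simulate any monotone circuit. For linear programs, the problem of proving lower bounds that hold for every positive margin was posed by de~Oliveira Oliveira and Pudl\'ak~\cite{OP19} and by Hrube\v{s}~\cite{Hru20}; see Part~\cite{Par26} for a recent account. We know of no earlier bound of this kind for semidefinite programs.

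Section~2 defines an operator $\Gamma_\Phi$ for every map $\Phi$ from the hypercube to positive semidefinite matrices. In Sections~3 and~4 we prove the following.
\begin{itemize}
\item
Every such map of order at most $2^n$ on $mn$ variables, where $m$ depends only on $\alpha$, can be averaged down to $n$ of the variables so that it becomes \emph{exactly} a sum of squares of polynomials of degree at most $\alpha n$ (Theorem~\ref{thm:main}). On these variables, $\Gamma_\Phi$ is dominated by level $\alpha n$ of the Lasserre hierarchy for all polytopes at once, including $P_{n,\rho}$ and $Q_{n,\rho}$ for every $\rho$ (Corollary~\ref{cor:dom}).
\item
For every $\eps>0$, every semidefinite relaxation of Max 3-XOR of size at most $2^{cN}$, where $c=c(\eps)>0$, has a point that satisfies all equations of some instance whose optimum is at most $\frac12+\eps$ (Theorem~\ref{thm:xor}).
\item
There is an absolute constant $c>0$ such that, for large $N$, the matrix~\eqref{eq:matching} has positive semidefinite rank greater than $2^{cN}$ for \emph{every} $\rho\in(0,1]$. Hence a semidefinite relaxation of the perfect matching polytope needs size $2^{\Omega(N)}$ to have any finite integrality gap (Theorem~\ref{thm:matching}). The exponent is optimal up to a constant factor.
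\item
Monotone semidefinite programs, and therefore also monotone circuits, need size $2^{\Omega(N)}$ to decide whether an $N$-vertex graph has a perfect matching (Corollary~\ref{cor:monotone}).
\end{itemize}

The difficulty in obtaining an exact statement is degeneracy. An approximation error is harmless if the matrices involved are well conditioned, but the values of $\Phi$ may have eigenvalues on arbitrarily many scales. Our main new tool, Proposition~\ref{prop:precond}, shows that after one round of averaging $\Phi$ takes the form $\Theta B\Theta^{\top}$, where $\Theta$ is a polynomial matrix of low degree and $B$ is well conditioned at almost every point. The degeneracy is then carried by $\Theta$, which needs no approximation. A second round of averaging deals with $B$. The ideas that we borrow are credited where they are used.

\section{Preliminaries}

We write $\mS^s_+$ for the cone of real positive semidefinite matrices of order $s$, $\|\cdot\|$ for the operator norm, $\|\cdot\|_F$ for the Frobenius norm and $|\cdot|$ for the Euclidean norm. Expectations and probabilities are uniform, and $\|F\|_2^2:=\E|F|^2$ for a vector-valued function $F$. We identify $\set{0,1}^n$ with $\pmo^n$ through $z_i=1-2x_i$, and put $z^I:=\prod_{i\in I}z_i$. A matrix-valued function has a unique expansion $A(z)=\sum_I\hat A(I)z^I$, which defines its degree. We call $A$ \emph{$k$-sos} if $A=GG^{\top}$ for some matrix-valued function $G$ of degree at most $k$. This property is preserved under sums and under taking principal submatrices.

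\subsection{The Lasserre operator}

A \emph{level-$k$ pseudoexpectation} is a linear functional $L$ on the real functions on the hypercube such that $L(1)=1$ and $L(p^2)\ge0$ whenever $\deg p\le k$. Let $P=\set{x\in[0,1]^n:\ell_j(x)\ge0,\ \forall j}$, where the $\ell_j$ are affine. Then $\Las^k(P)$ is the set of vectors $(L(x_1),\dots,L(x_n))$, where $L$ is a level-$(k+1)$ pseudoexpectation with $L(\ell_jp^2)\ge0$ for all $j$ and all $p$ of degree at most $k$. This is the convention of~\cite{AT18}. We apply $L$ to matrices entrywise. If $A$ is $k$-sos, then every such $L$ satisfies $L(A)\succeq0$ and $L(\ell_jA)\succeq0$.

\subsection{The operators $\Gamma_\Phi$}

Let $\Phi:\set{0,1}^N\to\mS^s_+$ be an arbitrary map. For $P=\{x\in[0,1]^N:\ell_j(x)\ge0,\ \forall j\}$, let $\Gamma_\Phi(P)$ be the set of vectors $(L(x_1),\dots,L(x_N))$, where $L$ is a linear functional on the real functions on $\set{0,1}^N$ such that
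\begin{itemize}
\item[($\Gamma1$)] $L(1)=1$;
\item[($\Gamma2$)] $L(\Phi)\succeq0$;
\item[($\Gamma3$)] $L(\ell_j\Phi)\succeq0$ for every $j$.
\end{itemize}
We call $s$ the \emph{size} of $\Gamma_\Phi$. Point evaluations show that $P_I\subseteq\Gamma_\Phi(P)$. Since $L$ is defined on all functions, every linear identity that holds among the lifted variables on the hypercube is imposed for free.

If $\Phi=\mu\mu^{\top}$, where $\mu$ lists the monomials of degree at most $k+1$, then $\Gamma_\Phi$ dominates $\Las^k$. If $\mu$ instead lists the indicator functions of a fixed family of subsets of $\set{0,1}^N$, we obtain a subset algebra lift in the sense of~\cite{BZ04,Zuc03}. Any further valid linear or semidefinite constraints can be appended to $\Phi$ as diagonal blocks.

\subsection{Semidefinite lifts}

A convex set $R$ has a \emph{semidefinite lift of size $s$} if it is an affine image of $\mS^s_+\cap\mathcal L$ for some affine space $\mathcal L$. The \emph{positive semidefinite rank} of a nonnegative matrix $(a_{ij})$ is the least $s$ for which there are $X_i,Y_j\in\mS^s_+$ with $a_{ij}=\tr(X_iY_j)$. We use the following standard consequence of semidefinite duality.

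\begin{lem}[see~\cite{FMPTW15,GPT13}]\label{lem:fact}
Suppose $R$ has a semidefinite lift of size $s$. For any finitely many points $p_j\in R$ and affine functions $\ell_i$ that are nonnegative on $R$, the matrix $(\ell_i(p_j))$ has positive semidefinite rank at most $s+1$.
\end{lem}

\section{Bad instances for every operator $\Gamma_\Phi$}

Arrange $mn$ variables in an array $y\in\pmo^{n\times m}$. A \emph{selector} is a vector $\sigma\in[m]^n$. It picks one variable from each row, and we write $y_\sigma:=(y_{1,\sigma_1},\dots,y_{n,\sigma_n})$. A \emph{$\sigma$-weight} is a function $w:\pmo^{n\times m}\to\mR$, possibly taking negative values, such that
\[
\E[w\mid y_\sigma=z]=1,\quad\forall z\in\pmo^n.
\]
Our main result is the following.

\begin{thm}\label{thm:main}
For every $\alpha\in(0,1)$ there is an integer $m$ such that the following holds for all sufficiently large $n$. Let $\Phi:\pmo^{n\times m}\to\mS^s_+$, where $s\le2^n$. Then for all but a $2^{-n}$ fraction of the selectors $\sigma$, there is a $\sigma$-weight $w$ such that
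\[
z\mapsto\E[w\Phi\mid y_\sigma=z]
\]
is $\alpha n$-sos.
\end{thm}

The proof occupies the next two subsections. We call $S\subseteq[n]\times[m]$ a \emph{partial transversal} if it has at most one position in each row, and we put $\chi_\sigma(y):=\prod_{i=1}^ny_{i,\sigma_i}$. We will use twice that multiplication by $\chi_\sigma$ turns a monomial of high degree in $y_\sigma$ into a monomial $y^S$ with $S$ a small partial transversal, and that there are far fewer such $S$ than selectors. Counting of this kind appears in the work of Smolensky~\cite{Smo87} and in the rank lifting theorem of Pitassi and Robere~\cite{PR18}.

\subsection{Removing the degeneracy}

Two lemmas are needed. The first one removes outliers without any reference to scale. It is a form of the reweighting lemma of Cohen et al.~\cite{CLMMPS15}, and is related to Forster's theorem~\cite{For02}.

\begin{lem}\label{lem:reweight}
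Let $\mathcal U$ be a linear space of maps from a finite set $\Omega$ to $\mR^s$, and let $\tau>0$. There is $\omega:\Omega\to[0,1]$ such that $\Pr[\omega<1]\le(\dim\mathcal U)/\tau$ and
\[
\omega(y)|F(y)|^2\le\tau\,\E\big[\omega|F|^2\big],\quad\forall F\in\mathcal U,\ y\in\Omega.
\]
\end{lem}

\begin{proof}
Let $A_y\succeq0$ be the matrix of the quadratic form $F\mapsto|F(y)|^2$ in a basis of $\mathcal U$. For $\theta>0$, choose $\omega\in[0,1]^\Omega$ to maximize $\E\omega$ subject to
\[
\omega(y)A_y\preceq\tau C,\quad\forall y\in\Omega,\qquad\text{where }C:=\E_y[\omega(y)A_y]+\theta\,\Id.
\]
The feasible region is compact and contains $0$. Increasing $\omega(y)$ only relaxes the constraints at the other points. So if $\omega(y)<1$, then $\tau C-\omega(y)A_y$ is singular, which gives $\omega(y)\tr(C^{-1}A_y)\ge\tau$. The average of $\omega(y)\tr(C^{-1}A_y)$ is at most $\dim\mathcal U$, and therefore $\Pr[\omega<1]\le(\dim\mathcal U)/\tau$. Now let $\theta\to0$ along a sequence on which $\omega$ converges and the set $\set{\omega<1}$ is constant.
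\end{proof}

The second lemma is the entropy argument behind Nayak's bound for quantum random access codes~\cite{Nay99}.

\begin{lem}\label{lem:entropy}
Suppose $\Psi:\pmo^N\to\mS^r_+$ satisfies $\E\Psi=\Id$ and $\Psi(y)\preceq\tau\,\Id$ for all $y$. Let $T_e:=\E[y_e\Psi]$. Then $\sum_{e=1}^N\|T_e\|_F^2\le2r\ln\tau$.
\end{lem}

\begin{proof}
View $\bigoplus_y2^{-N}\Psi(y)/r$ as a density matrix on classical bits $\mathsf Y_1,\dots,\mathsf Y_N$ and an $r$-dimensional system $\mathsf B$. Strong subadditivity of the von Neumann entropy~\cite{LR73} gives $H(\mathsf Y_1\cdots\mathsf Y_N\mid\mathsf B)\le\sum_eH(\mathsf Y_e\mid\mathsf B)$. The left side equals $N\ln2-\frac1r\E\tr(\Psi\ln\Psi)$. The terms on the right side are given by the same formula with $N=1$ and with $\E[\Psi\mid y_e]=\Id+y_eT_e$ in place of $\Psi$. Hence
\[
\sum_e\E\tr\big((\Id+y_eT_e)\ln(\Id+y_eT_e)\big)\le\E\tr(\Psi\ln\Psi)\le r\ln\tau.
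\]
Since $(1+t)\ln(1+t)+(1-t)\ln(1-t)\ge t^2$ on $[-1,1]$, the term indexed by $e$ is at least $\frac12\|T_e\|_F^2$.
\end{proof}

We write $\binom{n}{\le d}$ for the number of subsets of $[n]$ of size at most $d$.

\begin{prop}\label{prop:precond}
For every $\eta\in(0,\frac12)$ there is an integer $m$ such that the following holds for all sufficiently large $n$. Let $\Phi:\pmo^{n\times m}\to\mS^s_+$, where $s\le2^n$. For all but a $2^{-n}$ fraction of the selectors $\sigma$, there are a $\sigma$-weight $w$, an integer $q\le s\binom{n}{\le\eta n}$, an $s\times q$ matrix $\Theta(z)$ of degree at most $\eta n$, and positive definite matrices $B(z)$ of order $q$ such that
\[
\E[w\Phi\mid y_\sigma=z]=\Theta(z)B(z)\Theta(z)^{\top}\quad\text{and}\quad\|B(z)\|\le2^{\eta n},\quad\forall z\in\pmo^n,
\]
and $\E\tr(B^{-1})\le2q$.
\end{prop}

\begin{proof}
Let $\eps:=\eta/4$, and choose $m\ge2$ so that $160e\ln m\le\eps^2m^\eta$. Put $\tau:=m^{5n}$ and $K:=n^2(1-\eps)^{-n}$. For large $n$ we have $4K\le4n^22^{\eta n/2}\le2^{\eta n}$.

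Consider the span of the maps $y\mapsto y^S\Phi(y)^{1/2}v$, where $v\in\mR^s$ and $S$ has at most two positions in each row. Its dimension is at most $sm^{2n}\le2^{-n-1}\tau$. Apply Lemma~\ref{lem:reweight} to it to obtain $\omega$, and let $\mathcal U$ be the span multiplied by $\sqrt\omega$. Then
\begin{equation}\label{eq:flat}
\Pr[\omega<1]\le2^{-n-1},\qquad|F(y)|^2\le\tau\|F\|_2^2\quad\text{for all $F\in\mathcal U$ and all $y$}.
\end{equation}
Let $W\subseteq\mathcal U$ be spanned by the maps $\sqrt\omega\,y^S\Phi^{1/2}v$ in which $S$ is a partial transversal with $|S|<(1-\eta)n$. Then $\dim W\le4^nm^{(1-\eta)n}$. None of $\omega$, $\mathcal U$ and $W$ depends on $\sigma$.

\medskip
\noindent\emph{Step 1: a sequence of subspaces that ends in zero.}
Fix $z\in\pmo^n$. We reveal the entries of a random selector $\sigma$ one at a time, in an adaptive order, and construct subspaces $W=W_0,W_1,\dots,W_n$. If row $i$ is the $t$-th row to be revealed, let $\Pi_t$ denote multiplication by $(1+z_iy_{i,\sigma_i})/2$. We will have $W_t\subseteq\Pi_t\cdots\Pi_1W\subseteq\mathcal U$.

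Suppose $W_t$ has been constructed, where $t<n$, and let $r:=\dim W_t$. For each position $e$, define a symmetric operator $T_e$ on $W_t$ by $\langle T_eF,F'\rangle=\E[y_eF^{\top}F']$. Let $\Psi(y)$ be the Gram matrix of the values at $y$ of an orthonormal basis of $W_t$. Then $\E\Psi=\Id$, and $\Psi\preceq\tau\,\Id$ by~\eqref{eq:flat}. By Lemma~\ref{lem:entropy}, one of the $n-t$ unrevealed rows, say row $i$, satisfies
\[
\sum_{a=1}^m\|T_{i,a}\|_F^2\le\frac{2r\ln\tau}{n-t}.
\]
Take the first such row and reveal $\sigma_i$, which is uniform given everything revealed so far. Let $T:=z_iT_{i,\sigma_i}$. Decompose $W_t=W_t'\oplus W_t''$, where $W_t'$ is spanned by the eigenvectors of $T$ with eigenvalue at most $\eps$, and $W_t''$ by those with eigenvalue greater than $\eps$. Define $W_{t+1}:=\Pi_{t+1}W_t''$.

We have $\dim W_{t+1}\le\|T\|_F^2/\eps^2$, so the conditional expectation of $\dim W_{t+1}$ is at most $2r\ln\tau/(\eps^2m(n-t))$. Using $n!\ge(n/e)^n$, we obtain
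\[
\E\dim W_n\le4^nm^{(1-\eta)n}\cdot\frac1{n!}\left(\frac{10n\ln m}{\eps^2m}\right)^n\le\left(\frac{40e\ln m}{\eps^2m^\eta}\right)^n\le4^{-n}.
\]
Thus $W_n=\set0$ with probability at least $1-4^{-n}$. By a union bound, for all but a $2^{-n}$ fraction of the selectors this happens for every $z$. Fix such a selector $\sigma$.

\medskip
\noindent\emph{Step 2: no element of $W$ is too concentrated on one fibre.}
Fix $z$ again, and let $\Pi:=\Pi_n\cdots\Pi_1$, which is multiplication by the indicator of $\set{y:y_\sigma=z}$. We claim that
\begin{equation}\label{eq:fibre}
\|\Pi F\|_2^2\le2^nK\,\|F-\Pi F\|_2^2,\quad\forall F\in W.
\end{equation}
Let $F_0:=F$. Given $F_t\in W_t$, write $F_t=F_t'+F_t''$ according to the decomposition of $W_t$, and let $F_{t+1}:=\Pi_{t+1}F_t''$. Then $F_n=0$. Put
\[
a_t:=\|F_t-\Pi_{t+1}F_t\|_2,\qquad b_t:=\|(\Pi_{t+1}-\Pi)F_t\|_2,\qquad c_t:=\|F_t-\Pi F_t\|_2,
\]
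so that $c_t^2=a_t^2+b_t^2$. On $W_t$, the quadratic forms $\|\Pi_{t+1}F\|_2^2$ and $\|F-\Pi_{t+1}F\|_2^2$ are represented by $(\Id+T)/2$ and $(\Id-T)/2$. In particular, $W_t'$ and $W_t''$ are orthogonal for both forms. With $\kappa:=(1+\eps)/(1-\eps)$, this gives
\[
\|\Pi_{t+1}F_t'\|_2^2\le\kappa\,\|F_t'-\Pi_{t+1}F_t'\|_2^2\le\kappa a_t^2.
\]
Since $F_{t+1}=\Pi_{t+1}F_t-\Pi_{t+1}F_t'$, it follows that
\[
c_{t+1}\le b_t+\sqrt\kappa\,a_t\le\sqrt{1+\kappa}\,c_t\qquad\text{and}\qquad\|\Pi F_t-\Pi F_{t+1}\|_2\le\sqrt\kappa\,c_t.
\]
Summing over $t$ yields $\|\Pi F\|_2\le n(1+\kappa)^{n/2}c_0$. As $1+\kappa=2/(1-\eps)$, this is~\eqref{eq:fibre}.

\medskip
\noindent\emph{Step 3: duality.}
Let $A(z):=\E[\omega\Phi\mid y_\sigma=z]$. Let $\mathcal E$ be the space of maps $h:\pmo^n\to\mR^s$ with $h(z)\in\range A(z)$ for all $z$, equipped with the norm $\|\cdot\|_2$. Define
\[
\mathcal N:=\big\{A^{1/2}g\ :\ g:\pmo^n\to\mR^s,\ \ \hat g(I)=0\text{ whenever }|I|\le\eta n\big\},
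\]
and let $\mathcal C$ be the orthogonal complement of $\mathcal N$ in $\mathcal E$. An element $h\in\mathcal E$ lies in $\mathcal C$ if and only if $A^{1/2}h$ has degree at most $\eta n$. The map $h\mapsto A^{1/2}h$ is injective on $\mathcal E$, so $q:=\dim\mathcal C\le s\binom n{\le\eta n}$.

Given $\varphi=A^{1/2}g\in\mathcal N$, the map $F(y):=\chi_\sigma(y)\sqrt{\omega(y)}\,\Phi(y)^{1/2}g(y_\sigma)$ belongs to $W$, and $\E[|F|^2\mid y_\sigma=z]=|\varphi(z)|^2$. Thus~\eqref{eq:fibre} says that
\[
|\varphi(z)|^2\le2^nK\sum_{z'\ne z}|\varphi(z')|^2,\quad\forall\varphi\in\mathcal N,\ z\in\pmo^n.
\]
Fix $z$ and $u\in\range A(z)$. By this inequality, $(\varphi(z'))_{z'\ne z}\mapsto-u^{\top}\varphi(z)$ is a well-defined linear functional on the restrictions of the elements of $\mathcal N$. It is represented by vectors $h(z')\in\range A(z')$ with $\sum_{z'\ne z}|h(z')|^2\le2^nK|u|^2$. Setting $h(z):=u$, we obtain
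\begin{equation}\label{eq:section}
h\in\mathcal C,\qquad h(z)=u,\qquad\|h\|_2^2\le(K+2^{-n})|u|^2\le2K|u|^2.
\end{equation}

Let $H(z)$ be the $s\times q$ matrix whose columns are the values at $z$ of an orthonormal basis of $\mathcal C$. Then $\E\|H\|_F^2=q$, and $\Theta:=A^{1/2}H$ has degree at most $\eta n$. By~\eqref{eq:section}, $\range H(z)=\range A(z)$, and every nonzero eigenvalue of $H(z)^{\top}H(z)$ is at least $1/(2K)$. Let $Z(z)$ be the orthogonal projector onto $\ker H(z)$. Then $H(H^{\top}H+Z)^{-1}H^{\top}$ is the orthogonal projector onto $\range A$, and so
\[
A=\Theta\,(H^{\top}H+Z)^{-1}\,\Theta^{\top}.
\]
Finally, $\bar\omega(z):=\E[\omega\mid y_\sigma=z]$ lies in $[\frac12,1]$ by~\eqref{eq:flat}. Take $w(y):=\omega(y)/\bar\omega(y_\sigma)$ and $B:=\bar\omega^{-1}(H^{\top}H+Z)^{-1}$. Then $\|B\|\le4K\le2^{\eta n}$ and $\tr(B^{-1})\le\|H\|_F^2+q$, which proves the proposition.
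\end{proof}

The base $2$ in~\eqref{eq:fibre} is essential. It cancels against the number of fibres in~\eqref{eq:section}, and leaves a bound on $\|B\|$ whose exponent is as small as we wish.

\subsection{The well-conditioned case}

The next lemma is an approximate version of Theorem~\ref{thm:main}. Statements of this type are the subject of~\cite{LRS15,KL26}. We need one that involves no noise operator and allows rows of constant length, and we give a direct proof.

\begin{lem}\label{lem:approx}
Let $n\ge2$ and $d\ge0$, and let $\Xi:\pmo^{n\times k}\to\mS^r_+$. There are $d$-sos maps $\Sigma_\sigma$, one for each $\sigma\in[k]^n$, such that
\[
\E_\sigma\max_z\big\|\E[\Xi\mid y_\sigma=z]-\Sigma_\sigma(z)\big\|\le4^nk^{-d/4}\max_y\|\Xi(y)\|_F.
\]
\end{lem}

\begin{proof}
We first recall a known inequality (see~\cite{And88}): for $A,A'\succeq0$,
\begin{equation}\label{eq:sqrt}
\big\|(A^{1/2}-A'^{1/2})^2\big\|_F\le\|A-A'\|_F.
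\end{equation}
Indeed, if $u$ is a unit eigenvector of $A^{1/2}-A'^{1/2}$ with eigenvalue $\xi$, then $|u^{\top}(A-A')u|=|\xi|\,u^{\top}(A^{1/2}+A'^{1/2})u\ge\xi^2$. Square this and sum over an orthonormal eigenbasis.

Let $J(z)$ be the $r\times2^nr$ matrix with blocks $k^{-|I|/4}z^I\,\Id$ for $I\subseteq[n]$. We claim that there are matrices $Y_\sigma\succeq0$ with
\begin{equation}\label{eq:gram}
\E[\Xi\mid y_\sigma=z]=J(z)Y_\sigma J(z)^{\top},\qquad\E_\sigma\|Y_\sigma\|_F^2\le2^n\,\E\|\Xi\|_F^2.
\end{equation}
Suppose there is only one row. For $a\in[k]$, let $C_a:=\E[y_a\Xi]$, so that $A_\pm:=\E[\Xi\mid y_a=\pm1]=\E\Xi\pm C_a$. Put
\[
G_0:=\frac{A_+^{1/2}+A_-^{1/2}}2,\qquad G_1:=\frac{A_+^{1/2}-A_-^{1/2}}2,\qquad
Y_a:=\begin{pmatrix}G_0\\k^{1/4}G_1\end{pmatrix}\begin{pmatrix}G_0\\k^{1/4}G_1\end{pmatrix}^{\top}.
\]
Then $J(\pm1)Y_aJ(\pm1)^{\top}=(G_0\pm G_1)^2=A_\pm$. Since $G_0^2+G_1^2=\E\Xi$, inequality~\eqref{eq:sqrt} gives
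\[
\|Y_a\|_F=\|G_0^2+\sqrt k\,G_1^2\|_F\le\|\E\Xi\|_F+\sqrt k\,\|C_a\|_F.
\]
By Parseval's identity, $\E_a\|Y_a\|_F^2\le2(\|\E\Xi\|_F^2+\sum_a\|C_a\|_F^2)\le2\,\E\|\Xi\|_F^2$. If there are more rows, apply this construction to the first row, separately for each value $y'$ of the other rows. Then apply the induction hypothesis to the map $y'\mapsto Y_{\sigma_1}(y')\in\mS^{2r}_+$. This proves~\eqref{eq:gram}.

Let $J_0$ be obtained from $J$ by replacing the blocks with $|I|>d$ by zero, and let $\Sigma_\sigma:=J_0Y_\sigma J_0^{\top}$. We have $\|J\|,\|J_0\|\le2^{n/2}$ and $\|J-J_0\|\le2^{n/2}k^{-d/4}$. The error is therefore at most $2^{n+1}k^{-d/4}\|Y_\sigma\|_F$ at every $z$. The lemma follows from~\eqref{eq:gram}, because $2^{n+1}2^{n/2}\le4^n$.
\end{proof}

A small change of weights removes the terms of high degree exactly.

\begin{lem}\label{lem:degree}
Let $\mathcal V$ be a linear space of real functions on $\pmo^{n\times k}$, and let $d\ge0$. There are functions $w_\sigma$, one for each $\sigma\in[k]^n$, such that $\E[w_\sigma\mid y_\sigma=z]$ does not depend on $z$, the function $z\mapsto\E[w_\sigma f\mid y_\sigma=z]$ has degree at most $d$ for every $f\in\mathcal V$, and
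\[
\E_\sigma\|w_\sigma-1\|_2^2\le2^nk^{-d}\dim\mathcal V.
\]
\end{lem}

\begin{proof}
Let $S$ range over partial transversals. Let $\mathcal B$ be the span of the $y^S$ with $|S|<n$, and let $\mathcal W$ be the span of the $y^Sf$ with $|S|<n-d$ and $f\in\mathcal V$. Let $\Pi$ be the orthogonal projector onto $(\mathcal B+\mathcal W)\cap\mathcal B^\perp$. Its rank is at most $\dim\mathcal W\le2^nk^{n-d}\dim\mathcal V$.

Define $w_\sigma:=\chi_\sigma\cdot(\chi_\sigma-\Pi\chi_\sigma)$. As $\chi_\sigma\perp\mathcal B$, the function $\chi_\sigma-\Pi\chi_\sigma$ is orthogonal to $\mathcal B+\mathcal W$. For any function $f$, the coefficient of $z^I$ in $\E[w_\sigma f\mid y_\sigma=z]$ is the inner product of $\chi_\sigma-\Pi\chi_\sigma$ with $f\prod_{i\notin I}y_{i,\sigma_i}$. It vanishes if $f=1$ and $I\ne\emptyset$, and also if $f\in\mathcal V$ and $|I|>d$. Finally, the $k^n$ functions $\chi_\sigma$ are orthonormal, so $\sum_\sigma\|w_\sigma-1\|_2^2=\sum_\sigma\|\Pi\chi_\sigma\|_2^2$ is at most the rank of $\Pi$.
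\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose an integer $k\ge2^{224/\alpha}$. Next, choose $\eta\in(0,\frac12)$ so small that $\eta k\le\alpha/3$ and the binary entropy of $\eta$ is at most $1/k$. Let $m'$ be the integer given by Proposition~\ref{prop:precond} for this $\eta$, and put $m:=km'$. Let $d:=\lfloor\alpha n/3\rfloor$. For large $n$ we have $d\ge\alpha n/4$, and hence
\[
k^{d/4}\ge2^{14n},\qquad\binom{nk}{\le\eta nk}\le2^n.
\]
Split each row of $y$ into $k$ rows of length $m'$. We generate a uniform selector $\sigma\in[m]^n$ in two stages. A uniform $\sigma'\in[m']^{nk}$ produces an array $u:=y_{\sigma'}\in\pmo^{n\times k}$, and then a uniform $\sigma''\in[k]^n$ produces $y_\sigma=u_{\sigma''}$.

By Proposition~\ref{prop:precond}, with probability at least $1-2^{-nk}$ there is a $\sigma'$-weight $w'$ such that
\[
\E[w'\Phi\mid y_{\sigma'}=u]=\Theta(u)B(u)\Theta(u)^{\top},
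\]
where $\deg\Theta\le\eta nk\le\alpha n/3$, the order of $B$ is $q\le4^n$, $\|B\|\le2^n$, and $\E\tr(B^{-1})\le2q$. Fix such a $\sigma'$. If $q=0$, then $w:=w'$ works for every $\sigma''$, so assume $q\ge1$. Let $\beta:=2^{-5n}$, and let $\zeta(u)$ be the indicator of the event that $B(u)\not\succeq\beta\,\Id$. By Markov's inequality, $\E\zeta\le2q\beta\le2^{1-3n}$.

Let $\mu(u)$ be the vector of all monomials of degree at most $\eta nk$ in $u$, so that $|\mu|^2\le2^n$. Define
\[
\Xi:=\mu\mu^{\top}\otimes B,\qquad\Xi_0:=\mu\mu^{\top}\otimes\big(B-\beta(1-\zeta)\,\Id\big).
\]
These matrices have order at most $8^n$ and satisfy $0\preceq\Xi_0\preceq\Xi\preceq4^n\,\Id$. In particular, $\|\Xi_0\|_F\le2^{7n/2}$. Apply Lemma~\ref{lem:approx} to $\Xi_0$ to obtain $\Sigma=\Sigma_{\sigma''}$. Apply Lemma~\ref{lem:degree} to the span of the entries of $\Xi$, which has dimension at most $2^{6n}$, to obtain $w''=w_{\sigma''}$. We abbreviate $\E[\,\cdot\mid u_{\sigma''}=z]$ to $\E[\,\cdot\mid z]$. Each of the two terms of
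\[
\lambda:=\max_z\big\|\E[\Xi_0\mid z]-\Sigma(z)\big\|+4^n\|w''-1\|_2
\]
has mean at most $2^{6n}k^{-d/4}\le2^{-8n}$ over $\sigma''$. Thus $\lambda\le2^{-n-1}\beta$ with probability at least $1-2^{2-2n}$. Fix such a $\sigma''$. The two failure probabilities add up to at most $2^{-n}$, so it remains to construct $w$ for the resulting selector $\sigma$.

Let $\tilde\mu$ consist of the monomials in $\mu$ that contain none of the variables selected by $\sigma''$. Let $\tilde\Xi$, $\tilde\Xi_0$ and $\tilde\Sigma$ be the corresponding principal submatrices. Consider the symmetric matrix
\[
\Delta(z):=\E[w''\tilde\Xi\mid z]-\tilde\Sigma(z)-\beta\,\Id,
\]
which has degree at most $2d$. Since $\E[\tilde\mu\tilde\mu^{\top}\mid z]=\Id$, we can also write
\[
\Delta(z)=\E[(w''-1)\tilde\Xi\mid z]+\big(\E[\tilde\Xi_0\mid z]-\tilde\Sigma(z)\big)-\beta\,\E[\zeta\,\tilde\mu\tilde\mu^{\top}\otimes\Id\mid z].
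\]
Hence $\|\hat\Delta(I)\|\le\E\|\Delta\|\le\lambda+\beta\,2^n\,\E\zeta\le2^{-n}\beta$ for every $I\subseteq[n]$. The matrices $2^{-n}\beta\,\Id\pm\hat\Delta(I)$ are therefore positive semidefinite, and
\[
2^{-n}\beta\,\Id+z^I\hat\Delta(I)=\Big(\frac{1+z^I}2\Big)^2\big(2^{-n}\beta\,\Id+\hat\Delta(I)\big)+\Big(\frac{1-z^I}2\Big)^2\big(2^{-n}\beta\,\Id-\hat\Delta(I)\big).
\]
The left side is thus $2d$-sos when $|I|\le2d$, and it is a constant positive semidefinite matrix when $|I|>2d$. Summing over $I$ shows that $\beta\,\Id+\Delta$ is $2d$-sos. Consequently, so is $\E[w''\tilde\Xi\mid z]$.

By collecting the selected variables in each monomial of $\Theta$, we can write $\Theta(u)=\tilde\Theta(z)(\tilde\mu(u)\otimes\Id)$, where $z=u_{\sigma''}$ and $\deg\tilde\Theta\le\alpha n/3$. Then $\Theta B\Theta^{\top}=\tilde\Theta\,\tilde\Xi\,\tilde\Theta^{\top}$. We have $\E w''>0$ because $\|w''-1\|_2<1$. The function $w(y):=w'(y)\,w''(y_{\sigma'})/\E w''$ is a $\sigma$-weight, and
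\[
\E[w\Phi\mid y_\sigma=z]=\frac1{\E w''}\,\tilde\Theta(z)\,\E[w''\tilde\Xi\mid z]\,\tilde\Theta(z)^{\top}.
\]
This is $\alpha n$-sos, as $2d+\alpha n/3\le\alpha n$.
\end{proof}

\subsection{Comparison with the Lasserre operator}

Let $\sigma$ and $w$ be as in Theorem~\ref{thm:main}. A linear functional $L$ on functions of $z$ induces a linear functional on functions of $y$ by
\begin{equation}\label{eq:pull}
L^w(F):=L\big(z\mapsto\E[wF\mid y_\sigma=z]\big).
\end{equation}
Since $w$ is a $\sigma$-weight, $L^w(f(y_\sigma))=L(f)$ for every $f$. For a polytope $P\subseteq[0,1]^n$, let $P^\sigma\subseteq[0,1]^{n\times m}$ be obtained by imposing the inequalities of $P$ on $x_\sigma$.

\begin{cor}\label{cor:dom}
Let $\alpha$, $m$ and $n$ be as in Theorem~\ref{thm:main}, and let $\Gamma_\Phi$ be an operator of size at most $2^n$ on $[0,1]^{n\times m}$. For all but a $2^{-n}$ fraction of the selectors $\sigma$,
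\[
\set{x_\sigma:x\in\Gamma_\Phi(P^\sigma)}\supseteq\Las^{\lfloor\alpha n\rfloor}(P)\quad\text{for every polytope }P\subseteq[0,1]^n.
\]
\end{cor}

\begin{proof}
Let $A(z):=\E[w\Phi\mid y_\sigma=z]$, and let $L$ certify a point of $\Las^{\lfloor\alpha n\rfloor}(P)$. Then $L^w(1)=1$, $L^w(\Phi)=L(A)\succeq0$, and $L^w(\ell_j(x_\sigma)\Phi)=L(\ell_jA)\succeq0$. So $L^w$ satisfies ($\Gamma1$)--($\Gamma3$), and it agrees with $L$ on the selected variables.
\end{proof}

For example, Au and Tun\c{c}el~\cite{AT18} show that $P_{n,\rho}$ has Lasserre rank $n$ when $0<\rho\le\frac{n^2-1}{2n^{n+1}-n^2-1}$, and that $Q_{n,\rho}$ has Lasserre rank $n$ when $0<\rho<\frac{n+1}{2^{n+2}-n-3}$. For every operator $\Gamma_\Phi$ of size at most $2^n$, there is therefore one selector $\sigma$ such that $\Gamma_\Phi$ misses the integer hulls of $P^\sigma_{n,\rho}$ and $Q^\sigma_{n,\rho}$ throughout these ranges.

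We also obtain a version, for linear degree, of the lifting theorems of~\cite{LRS15,KL26} in which no margin appears.

\begin{cor}\label{cor:pattern}
Let $\alpha$, $m$ and $n$ be as in Theorem~\ref{thm:main}. If a nonnegative function $f$ on $\pmo^n$ is not $\alpha n$-sos, then the matrix $(f(y_\sigma))_{\sigma,y}$ has positive semidefinite rank greater than $2^n$.
\end{cor}

\begin{proof}
Suppose $f(y_\sigma)=\tr(X_\sigma\Phi(y))$, with positive semidefinite factors of order at most $2^n$. Choose $\sigma$ and $w$ such that $\E[w\Phi\mid y_\sigma=z]=G(z)G(z)^{\top}$ with $\deg G\le\alpha n$. Then $f(z)=\|X_\sigma^{1/2}G(z)\|_F^2$, a contradiction.
\end{proof}

\section{Integrality gaps of semidefinite relaxations}

We now apply Theorem~\ref{thm:main} to relaxations that are fixed before the objective function is known. A \emph{relaxation of Max 3-XOR} on $N$ variables is a convex set that contains the vector $(y^S)_{|S|=3}$ for every $y\in\pmo^N$. A point $p$ of the relaxation \emph{satisfies} the equation $y^S=b$ if $p_S=b$.

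\begin{thm}\label{thm:xor}
For every $\eps>0$ there is $c>0$ such that the following holds for all sufficiently large $N$. Let $R$ be a relaxation of Max 3-XOR on $N$ variables with a semidefinite lift of size at most $2^{cN}$. Then there is an instance in which no assignment satisfies more than a $\frac12+\eps$ fraction of the equations, while some point of $R$ satisfies all of them.
\end{thm}

\begin{proof}
By results of Grigoriev~\cite{Gri01} and Schoenebeck~\cite{Sch08}, there is $\alpha=\alpha(\eps)\in(0,1)$ with the following property. For all large $n$, there is an instance $\set{z^{S_j}=b_j}$ on $n$ variables with optimum at most $\frac12+\eps$, together with a level-$\lfloor\alpha n\rfloor$ pseudoexpectation $L$ such that $L(z^{S_j})=b_j$ for all $j$.

Take $m$ from Theorem~\ref{thm:main}, and let $n:=\lfloor N/m\rfloor$ and $c:=1/(2m)$. Arrange $mn$ of the variables in an array and fix the others to $1$. Write $R=\pi(\mS^s_+\cap\mathcal L)$ with $\pi$ affine, and let $\Phi(y)\in\mS^s_+\cap\mathcal L$ be a preimage of $(y^S)_{|S|=3}$. Take $\sigma$ and $w$ from Theorem~\ref{thm:main}, and define $L^w$ by~\eqref{eq:pull}. The matrix $L^w(\Phi)$ is positive semidefinite. It is also an affine combination of the matrices $\Phi(y)$, so it lies in $\mathcal L$. Hence $\pi(L^w(\Phi))=(L^w(y^S))_{|S|=3}$ belongs to $R$. This point satisfies the copy of the instance on the variables $y_\sigma$.
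\end{proof}

Our second application concerns a polytope over which one can optimize in polynomial time. For a vertex set $U$, we let $\delta(U)$ denote the set of edges with exactly one end in $U$.

\begin{thm}\label{thm:matching}
There is $c>0$ such that the following statements hold for all sufficiently large even $N$.
\begin{itemize}
\item[(i)] For every $\rho\in(0,1]$, the matrix~\eqref{eq:matching} has positive semidefinite rank greater than $2^{cN}+1$.
\item[(ii)] If a convex set $R$ contains the perfect matching polytope of $K_N$ and has a semidefinite lift of size at most $2^{cN}$, then there is an odd set $U$ such that $\inf\big\{\sum_{e\in\delta(U)}p_e:p\in R\big\}\le0$.
\end{itemize}
\end{thm}

Every perfect matching meets $\delta(U)$, so (ii) says that $R$ has an infinite integrality gap for minimum cost perfect matching, already with costs in $\set{0,1}$. On the other hand, the polytope itself has a linear lift of size $2^{O(N)}$~\cite{FFGT15}. The proof uses Grigoriev's pseudoexpectation for parity constraints on an expander, whose short construction we recall.

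\begin{lem}[Grigoriev~\cite{Gri01}]\label{lem:tseitin}
Let $h>0$, and let $H=(V,E)$ be a graph on $\nu$ vertices with maximum degree at most $4$ in which $|\delta(A)|\ge h|A|$ whenever $|A|\le\nu/2$. Suppose $t:=\lfloor h\nu/8\rfloor\ge4$. For every $b\in\pmo^V$, there is a level-$t$ pseudoexpectation $L$ on $\pmo^E$ with $L(z^{\delta(v)})=b_v$ for all $v\in V$.
\end{lem}

\begin{proof}
Every cut $S$ with $|S|\le2t$ equals $\delta(A)$ for a unique set $A$ with $|A|\le\nu/2$, and this set satisfies $|A|\le\nu/4$. Let $L(z^S):=\prod_{v\in A}b_v$ for these $S$, and let $L(z^S):=0$ for all other $S$. Call two edge sets of size at most $t$ equivalent if their symmetric difference is a cut. If $S$ and $S'$ are equivalent to $S_0$, then $L(z^Sz^{S'})=L(z^Sz^{S_0})L(z^{S'}z^{S_0})$, because the symmetric difference of two vertex sets of size at most $\nu/4$ has size at most $\nu/2$. So the matrix $(L(z^Sz^{S'}))_{|S|,|S'|\le t}$ is block diagonal, with positive semidefinite blocks of rank one.
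\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matching}]
If (ii) fails for $R$, let $\rho\in(0,1]$ be the least of the infima over all odd $U$. Lemma~\ref{lem:fact} then contradicts (i). It therefore suffices to prove (i). We first construct a small family of odd sets and matchings that is hard for sums of squares of low degree. We then hide it in $K_N$ by a random relabelling, a device that goes back to Raz and Wigderson~\cite{RW92}, and apply Theorem~\ref{thm:main} to both sides of a factorization.

There is $h\in(0,1)$ such that, for all large $\nu$, some $4$-regular graph $H_0$ on $\nu$ vertices has $|\delta(A)|\ge2h|A|$ whenever $|A|\le\nu/2$; a random $4$-regular graph will do. Let $\alpha:=h/200$, take $m$ from Theorem~\ref{thm:main}, and let $\nu:=\lfloor N/(16m)\rfloor$. We show that the rank is greater than $2^{2\nu}$, which gives (i) with $c=1/(9m)$.

\medskip
\noindent\emph{Step 1: the small family.}
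Obtain $H$ from $H_0$ by deleting one edge, and call one of the two halves of that edge the \emph{root}. All cuts of $H_0$ have even size, so $H$ satisfies the hypothesis of Lemma~\ref{lem:tseitin}. At each vertex of $H_0$ we place eight \emph{terminals}: its four half-edges $1,2,3,4$, and four new elements $3',4',3'',4''$. The \emph{wires} are the following disjoint pairs of terminals: the two halves of each edge of $H$, and the pairs $\set{3',3''}$ and $\set{4',4''}$ at each vertex. The \emph{switches} are the ordered quadruples $(3,3',4',4)$ and $(1,2,3'',4'')$ at each vertex. There are $n_1:=4\nu-1$ wires and $n_2:=2\nu$ switches. The switches partition the terminals, and the root lies in no wire.

For $z\in\pmo^{n_1}$, let $U(z)$ be the odd set consisting of the root and all wires $j$ with $z_j=-1$. For $z'\in\pmo^{n_2}$, let $M(z')$ be the perfect matching of the terminals that contains, on the $i$-th switch $(a_1,a_2,a_3,a_4)$, the edges $a_1a_2$ and $a_3a_4$ if $z'_i=1$, and the edges $a_1a_3$ and $a_2a_4$ if $z_i'=-1$. Let
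\[
f(z,z'):=|M(z')\cap\delta(U(z))|.
\]
We claim that $f-\rho$ is not $6\alpha\nu$-sos for any $\rho>0$.

Let $b_v:=-1$ if the root is at $v$, and $b_v:=1$ otherwise. An even number of the half-edges at $v$ lie in $U(z)$ if and only if $z^{\delta(v)}=b_v$, where $\delta(v)$ is taken in $H$. In this case, one of the pairings $12|34$, $13|24$ and $14|23$ has no pair that crosses $U(z)$. The first switch at $v$ joins $3,4$ to $3',4'$ in either order, and the second switch offers $12|3''4''$ and $13''|24''$. Together with the two inner wires, they realize each of the three pairings. We can therefore set the variables of the two inner wires and the two switches at $v$ so that no matching edge at $v$ crosses $U(z)$. If $z^{\delta(v)}\ne b_v$, we set these four variables to $1$.

This expresses every variable as a polynomial of degree at most $4$ in the edge variables of $H$. After the substitution, $f=\sum_vf_v$, where $\deg f_v\le4$ and $f_v=f_vg_v$ for $g_v:=(1-b_vz^{\delta(v)})/2$. The pseudoexpectation $L$ of Lemma~\ref{lem:tseitin} has $L(g_v^2)=L(g_v)=0$, and so $L(f_v)=0$ by the Cauchy--Schwarz inequality. Thus $L(f-\rho)=-\rho<0$. As $4\cdot6\alpha\nu\le\lfloor h\nu/8\rfloor$ for large $\nu$, the claim follows.

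\medskip
\noindent\emph{Step 2: hiding the family.}
Suppose that $|M\cap\delta(U)|-\rho=\tr(X_UY_M)$ for all $U$ and $M$, where $X_U,Y_M\in\mS^s_+$ and $s\le2^{2\nu}$. To the terminals we add, on new elements, $m-1$ \emph{decoy pairs} for each wire and $m-1$ ordered \emph{decoy quadruples} for each switch. The total number of elements is even and at most $16m\nu$. We add \emph{padding pairs} until there are $N$ elements.

Choose, uniformly and independently, selectors $\sigma\in[m]^{n_1}$ and $\sigma'\in[m]^{n_2}$ and a bijection from the elements to the vertices of $K_N$. Form an $n_1\times m$ array of pairs, whose $j$-th row has wire $j$ in position $\sigma_j$ and its decoys in the other positions. In the same way, use $\sigma'$ to form an $n_2\times m$ array of quadruples. Let $\mathbf a$ be the image in $K_N$ of the array of pairs together with the root. Let $\mathbf b$ be the image of the array of quadruples together with the set of all decoy pairs and padding pairs. Because the bijection is uniform, the distribution of $\mathbf a$ is the same for every value of $\sigma$. So $\mathbf a$ is independent of $\sigma$, and likewise $\mathbf b$ is independent of $\sigma'$.

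For $y\in\pmo^{n_1\times m}$, let $U_{\mathbf a}(y)$ consist of the root and all pairs of the array whose entry in $y$ is $-1$. For $y'\in\pmo^{n_2\times m}$, let $M_{\mathbf b}(y')$ consist of all decoy pairs and padding pairs, and of the two edges that $y'$ prescribes on each quadruple. These are an odd set and a perfect matching of $K_N$, and they are determined by $(\mathbf a,y)$ and $(\mathbf b,y')$ respectively. No decoy pair crosses $U_{\mathbf a}(y)$, and the decoy quadruples and padding pairs are disjoint from it. Therefore
\begin{equation}\label{eq:embed}
\tr\big(X_{U_{\mathbf a}(y)}Y_{M_{\mathbf b}(y')}\big)=f(y_\sigma,y'_{\sigma'})-\rho,\quad\forall y,y'.
\end{equation}

Conditionally on $\mathbf a$, the conclusion of Theorem~\ref{thm:main} holds for the map $y\mapsto X_{U_{\mathbf a}(y)}$ and the selector $\sigma$ with probability at least $1-2^{-n_1}$. Conditionally on $\mathbf b$, it holds for $y'\mapsto Y_{M_{\mathbf b}(y')}$ and $\sigma'$ with probability at least $1-2^{-n_2}$. Fix an outcome in which both hold, with weights $w,w'$ and averages $GG^{\top}$, $G'G'^{\top}$. Multiply~\eqref{eq:embed} by $w(y)w'(y')$, and average over all $y,y'$ with $y_\sigma=z$ and $y'_{\sigma'}=z'$. This gives
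\[
f(z,z')-\rho=\big\|G(z)^{\top}G'(z')\big\|_F^2.
\]
The entries of $G(z)^{\top}G'(z')$ have degree at most $\alpha(n_1+n_2)\le6\alpha\nu$, which contradicts Step~1.
\end{proof}

Since $\rho$ is arbitrary, Theorem~\ref{thm:matching} also applies to programs that only decide feasibility. In analogy with the linear model of~\cite{OP19}, a \emph{monotone semidefinite program of size $s$} for a graph property is a compact set $R$ of nonnegative edge vectors, with a semidefinite lift of size $s$, such that a graph has the property if and only if it contains the support of some point of $R$.

\begin{cor}\label{cor:monotone}
For even $N$, monotone semidefinite programs and monotone Boolean circuits that decide whether an $N$-vertex graph has a perfect matching have size $2^{\Omega(N)}$.
\end{cor}

\begin{proof}
Let $R$ be such a program of size $s$. After scaling, all coordinates of its points are at most $1$. For odd $U$, the graph $K_N-\delta(U)$ has no perfect matching. By compactness, there is thus $\rho\in(0,1]$ such that $\sum_{e\in\delta(U)}p_e\ge\rho$ for all $p\in R$ and all odd $U$. For each perfect matching $M$, choose $p^M\in R$ supported in $M$. Then
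\[
|M\cap\delta(U)|-\rho=\Big(\sum_{e\in\delta(U)}p^M_e-\rho\Big)+\sum_{e\in\delta(U)}\big(\mathbf 1_{e\in M}-p^M_e\big).
\]
By Lemma~\ref{lem:fact}, this matrix has positive semidefinite rank at most $s+1+\binom N2$, and Theorem~\ref{thm:matching} applies.

Given a monotone circuit, introduce a variable $p_g\in[0,1]$ for each input and each gate. If the gate $g$ has inputs $g'$ and $g''$, impose $p_g\le p_{g'}+p_{g''}$ for an OR gate, and $p_g\le p_{g'}$ and $p_g\le p_{g''}$ for an AND gate. Fix the output variable to $1$. The projection onto the input variables is a monotone semidefinite program for the same property, and its size is linear in the number of inputs and gates.
\end{proof}

For monotone circuits, the first superpolynomial bound for matching is due to Razborov~\cite{Raz85}. The best earlier bound that we know of is $2^{N^{1/3-o(1)}}$, by Cavalar, G\"o\"os, Riazanov, Sofronova and Sokolov~\cite{CGRSS25}. Their bounds hold for bipartite graphs as well, whereas ours relies on odd cuts.

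We have not tried to optimize the constants, and the value of $m$ in Theorem~\ref{thm:main} is very large. Our proof also uses that the degree is linear in $n$. We do not know whether an exact comparison holds for much smaller degrees and correspondingly smaller sizes, with $m$ polynomial in $n$.

Finally, we return to the suggestion in~\cite{AT18} of an operator that adapts its variables to the instance. Corollary~\ref{cor:dom} shows that adaptation is necessary, and that a little of it is not enough. An operator on $N$ variables that selects $\Phi$ from a list of $2^{o(N)}$ maps, each of size $2^{o(N)}$, is dominated by the operator given by their direct sum, to which the corollary applies. With unrestricted adaptation, on the other hand, size alone gives no such bound. Suppose $P_I=\emptyset$, and let $\Phi$ be diagonal, with $\Phi_{jj}(x)=1/|\ell_j(x)|$ if $\ell_j\ge0$ is the first inequality that $x$ violates, and $\Phi_{jj}(x)=0$ otherwise. Then $\sum_j\ell_j\Phi_{jj}=-1$, and so $\Gamma_\Phi(P)=\emptyset$. General lower bounds for fully adaptive operators, a class that includes those of Bienstock and Zuckerberg, must therefore take into account how the lifted variables and the identities among them are found.

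\end{document}
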